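# The Newlander–Nirenberg theorem for singular spaces

Claude

*Autonomous unpublished manuscript*

## Abstract

It is shown that a real analytic set with arbitrary singularities, carrying a $C^\infty$ almost complex structure whose Nijenhuis tensor vanishes on the regular part, is a maximal complex analytic space. If the set is normal, then the holomorphic charts are diffeomorphisms. Thus normal complex spaces are exactly the normal real analytic sets with an integrable almost complex structure. An example shows that smooth charts need not exist without normality. As an application, every smooth integrable $\bar\partial$-operator on a vector bundle over a normal complex space defines a holomorphic structure.

## 1. Introduction

The Newlander–Nirenberg theorem [NN] recognizes complex manifolds by a tensor $J$ and one differential equation. A singular complex space also carries such a tensor, acting on its real differentials ([Ve, §2], [Ku, §5]), but a converse has been missing. Verbitsky [Ve, Definition 2.11], for instance, calls $J$ integrable if it comes from a complex space, without a differential criterion. Kurbach [Ku] proved a linear version: over a maximal complex space, tame integrable real analytic $\bar\partial$-operators on torsion-free sheaves define holomorphic structures. There the complex space is given in advance.

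This paper solves the nonlinear problem, for smooth $J$ and with no restriction on the singularities. A reduced complex space is called *maximal* if every continuous function germ that is holomorphic on the regular part is holomorphic.

**Theorem (6.4 and 6.5).** *Let $X$ be a real analytic subset of a real analytic manifold $M$, and let $X^\circ$ be its set of manifold points. Let $J$ be a $C^\infty$ endomorphism of $TM$ that induces on $X^\circ$ an almost complex structure with vanishing Nijenhuis tensor. Denote by $\mathcal O_{X,J}$ the sheaf of continuous functions on $X$ that are holomorphic on $X^\circ$.*

1. *$(X,\mathcal O_{X,J})$ is a maximal complex analytic space.*
2. *Its normalization map is $C^\infty$ as a map into $M$.*
3. *If the real analytic germ of $X$ at $x$ is normal, then there is a $C^\infty$ diffeomorphism of this germ onto a normal complex analytic germ that is biholomorphic for $\mathcal O_{X,J}$. It can be chosen real analytic if $J$ is real analytic.*

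The structure $J$ need not be integrable, or even satisfy $J^2=-1$, away from $X$. The real analyticity of $X$ is a necessary condition in part 3, since every complex space has it. Applied to the total space of a vector bundle, part 3 extends the theorem of Koszul and Malgrange [KM]:

**Corollary (7.1).** *A $C^\infty$ $\bar\partial$-operator on a vector bundle over a normal complex space, integrable on the regular part, has local holomorphic $C^\infty$ frames.*

The theorem appears to be new even for real analytic $J$. For pseudoholomorphic curves, see Micallef and White [MW]. Isolated singularities are related to the filling of pseudoconcave ends [MD]. Newlander–Nirenberg theorems for $b$-manifolds and for manifolds with generalized corners are proved in [BF] and [AJ].

The proof borrows several ideas. Splitting the complexification is the method of Eckmann and Frölicher [EF] for analytic structures on manifolds. Solving on a resolution and descending to weakly holomorphic objects follows [Ku]. The rectangles of Section 4 are a formal version of those of Blumenthal and Hebda [BH], and factors of a product are recovered from iterated singular loci in the spirit of Ephraim [Ep]. Section 5 combines twisted Koszul complexes ([TT], [Bl]) with Kuranishi's method [Kur]. Its result is related to the theory of formal modifications ([Bi], [Ko]), but is proved directly.

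Section 2 contains the definitions and the quoted results, and Section 3 the example. Section 4 proves a product decomposition of the normalized complexification, and Section 5 a convergence theorem for formal functions. The main theorem is proved in Section 6, which begins with an outline. Section 7 treats $\bar\partial$-operators, and Section 8 lists open questions.

## 2. Almost complex structures on real analytic sets

*Smooth* means $C^\infty$. A map on a closed subset of a manifold is smooth if it is locally the restriction of a smooth map. Analytic sets are closed, and $\mathfrak m$ denotes a maximal ideal.

**Definition 2.1.** Let $X\subseteq M$ be a real analytic set. Let $X^\circ$ be the dense open set of points at which $X$ is an analytic submanifold, of any dimension. An *almost complex structure on $X$* is a smooth endomorphism $J$ of $TM$ that preserves $TX^\circ$ and has square $-1$ there. It is *integrable* if its Nijenhuis tensor vanishes on $X^\circ$. A germ of $X$ is *normal* if its ring of real analytic functions is an integrally closed domain.

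An endomorphism of the sheaf of differentials, as in [Ve] and [Ku], lifts locally to such a $J$. All questions below are local. If $Z$ is a normal complex space, then the complexification of its underlying real analytic set is $Z\times\bar Z$, which is normal.

Besides standard tools (the Łojasiewicz inequality, curve selection, Remmert's proper mapping theorem), the following results are used.

**(F1)** [Ma, Chapter VI]. If a smooth function vanishes on a real analytic germ, then its Taylor series lies in the ideal generated by the analytic functions vanishing on the germ. The sheaf $\mathcal E$ of smooth functions is flat over the analytic functions. For a coherent analytic sheaf $\mathcal N$, a section of $\mathcal E\otimes\mathcal N$ is zero if its Taylor series at all points are zero.

**(F2)** [Ar]. Over $\mathbb R$ or $\mathbb C$, formal solutions of analytic equations can be approximated to any order by convergent solutions. The same holds for isomorphisms between completions of analytic algebras.

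**(F3)** [BM1]. Let $\pi:W\to U$ be a proper real analytic map of manifolds whose image is a real analytic set, and let $G$ be smooth on $W$. Suppose that for each $z\in\pi(W)$ there is a smooth $f_z$ such that $G-f_z\circ\pi$ vanishes to infinite order along $\pi^{-1}(z)$. Then $G=f\circ\pi$ for a smooth $f$.

**(F4)** [BM2], [GK, §4]. Reduced complex spaces have resolutions that commute with local isomorphisms. Holomorphic vector fields lift to these *functorial* resolutions.

**(F5)** A continuous function on a complex manifold is holomorphic if it is holomorphic off a nowhere dense set that is real analytic in some smooth local coordinates. This is Morera's theorem, applied stratum by stratum.

**(F6)** [EGA, §7.5]. For complete Noetherian local $\mathbb C$-algebras with residue field $\mathbb C$, the completed tensor product of two domains is a domain, and that of two normal domains is normal.

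The *holomorphic part* of a smooth function at a point with holomorphic coordinates $u$ is its Taylor series with $\bar u$ set to zero. It is compatible with pull-back by holomorphic maps.

**Lemma 2.2.** *Let $\pi:W\to Z$ be a resolution of a normal germ $(Z,0)$ such that $E=\pi^{-1}(0)$ is a normal crossing divisor. Let $g_e\in\hat{\mathcal O}_{W,e}$ be given for all $e\in E$. Suppose that $E$ is covered by coordinate polydiscs $U$, with $E\cap U$ a union of hyperplanes $E_i=\{u_i=0\}$, such that for each $i$ there is a series in $\mathcal O(E_i)[[u_i]]$ whose expansion at every $e\in E_i$ is $g_e$. Then there is a unique $f\in\hat{\mathcal O}_{Z,0}$ with $\pi^*f=g_e$ for all $e$.*

*Proof.* Let $\mathcal I$ be the reduced ideal of $E$. On $U$, the map $\mathcal O/\mathcal I^k\to\bigoplus_i\mathcal O/(u_i^k)$ is injective. The given series define a section of the target. It lies in the image after completion at each point, hence in the image. The resulting sections of $\mathcal O/\mathcal I^k$ patch, because they are determined by the $g_e$. Finally, $\varprojlim H^0(E,\mathcal O/\mathcal I^k)=\hat{\mathcal O}_{Z,0}$ by normality and Grauert's comparison theorem [BS, Chapter III]. ∎

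## 3. Example of an integrable structure without smooth holomorphic charts

Let $C\subset\mathbb C^2$ be the curve germ $x=t^4$, $y=t^5+t^7$. Consider Zariski's differential [Za]
$$\alpha=4x\,dy-5y\,dx,\qquad \alpha|_C=8t^{10}dt .$$
Give $\mathbb C^3$ the almost complex structure $J$ with $(1,0)$-forms $dx$, $dy$ and $dw-\bar\alpha$, and put $X=C\times\mathbb C$.

**Proposition 3.1.** *The polynomial structure $J$ is integrable on $X$, but no holomorphic map $(X,0)\to\mathbb C^m$ is a diffeomorphism onto its image.*

*Proof.* The functions $t$ and $\omega=w-\frac8{11}\bar t^{11}$ are holomorphic coordinates on $X^\circ$. By (F5), every germ in $\mathcal O_{X,J}$ is a convergent series $\phi(t,\omega)$.

Suppose that $\phi$ is smooth on $X$. Restrict it to $w=0$ and take the terms of its Taylor series that involve $\bar t$ only. They form the series $\phi(0,-\frac8{11}\bar t^{11})$, which must be a power series in $\bar x$ and $\bar y$. The orders of such series lie in the semigroup generated by $4$ and $5$, which does not contain $11$. Hence $\partial_\omega\phi(0)=0$. So no smooth holomorphic map immerses the line $\{0\}\times\mathbb C\subset X$ at the origin. ∎

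## 4. Product decomposition of the complexification

Let $Y\subseteq(\mathbb C^N,0)$ be an irreducible germ of dimension $n\ge1$, with coordinates $x=(x_1,\dots,x_N)$. Let $R=\hat{\mathcal O}_{Y,0}$, with fraction field $K$ and integral closure $S$. Then $S$ is the completed local ring of the normalization $Y^\nu$. The vectors in $K^N$ tangent to $Y$ form an $n$-dimensional Lie algebra $\mathcal T$ of derivations of $K$.

Assume that $P$ and $Q=1-P$ are $N\times N$ matrices over $\mathbb C[[x]]$ which induce complementary projections of $\mathcal T$ onto subspaces $\mathcal T_1$ and $\mathcal T_2$, each closed under brackets. Put
$$S_1=\{f\in S:\mathcal T_2f=0\},\qquad S_2=\{f\in S:\mathcal T_1f=0\}.$$

An *arc* of a complete local $\mathbb C$-algebra is a local homomorphism to $\mathbb C[[t]]$. A *rectangle* is a series $F\in\mathbb C[[s,t]]^N$ with
$$F(0)=0,\qquad Q(F)F_s=0,\qquad P(F)F_t=0.$$
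Its *diagonal* is $F(t,t)$, and its *sides* are $F(s,0)$ and $F(0,t)$.

**Lemma 4.1.** *A rectangle is determined by its diagonal. It is also determined by its two sides.*

*Proof.* One has $F_t=Q(F)(F_s+F_t)$. So $G(s,w)=F(s,s+w)$ satisfies $G_w=Q(G)G_s$, which determines $G$ from $G(s,0)$. Differentiating the two equations and adding gives
$$F_{st}=-\partial_t(Q(F))F_s-\partial_s(P(F))F_t=:\Gamma(F)(F_s,F_t),\tag{4.1}$$
where $\Gamma(F)$ is bilinear. This determines the mixed terms of $F$ by induction on the degree. ∎

**Theorem 4.2.**

1. *$S_1$ and $S_2$ are normal complete Noetherian local rings, and multiplication $S_1\hat\otimes S_2\to S$ is an isomorphism.*
2. *For all arcs $a$ of $S_1$ and $b$ of $S_2$, the series $x(a(s),b(t))$ is a rectangle.*
3. *Each $S_i$ is isomorphic to the completed local ring of a normal complex analytic germ.*

*Proof.* **Step 1: a two-point map.** Choose a resolution $W\to Y^\nu$ whose fiber $E$ over the origin is a normal crossing divisor. Take coordinates $u$ centred at $e\in E$, and let $B=\mathbb C[[u]]$, with fraction field $L$. The resolution has generic rank $n$. Hence $S$ embeds in $B$, and $\mathcal T\otimes_KL=\bigoplus L\partial_{u_i}$. The equation
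$$\sum w_i\partial_{w_i}G=Q(G)\sum w_i\partial_{u_i}G,\qquad G|_{w=0}=x(u)\tag{4.2}$$
has a unique solution $G\in B[[w]]^N$, found degree by degree in $w$. Put $F(u,v)=G(u,v-u)$.

**Claim.** *The assignment $x\mapsto F$ extends to a homomorphism $\Phi_e:S\to\mathbb C[[u,v]]$ such that:*

- (a) *$F(u,u)=x(u)$, $Q(F)\partial_{u_i}F=0$ and $P(F)\partial_{v_i}F=0$;*
- (b) *$\Phi_e(f)$ is annihilated by $\mathcal T_2$ acting in $u$ and by $\mathcal T_1$ acting in $v$;*
- (c) *$\Phi_e(f)=f(u)$ for $f\in S_1$, and $\Phi_e(f)=f(v)$ for $f\in S_2$.*

As in Lemma 4.1, (a) implies (4.2). So $\Phi_e$ does not depend on the coordinates.

The Claim is checked at the generic point. The Taylor map
$$T:L\to L[[y]],\qquad Tf=\sum_\alpha(\partial^\alpha f)\,y^\alpha/\alpha!$$
is an injective ring homomorphism with $T\partial_{u_i}=\partial_{y_i}T$. Applied to the coefficients of the powers of $w$, it embeds $\mathbb C[[u,v]]=B[[w]]$ in $L[[y,y']]$, where $y'=y+w$. It turns $\partial_u,\partial_v$ into $\partial_y,\partial_{y'}$. In the larger ring, formal series in $x$ are evaluated by Taylor expansion at $x(u)$.

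Under $T$, the spaces $\mathcal T_1$ and $\mathcal T_2$ span complementary involutive distributions on the formal disc over the field $L$. By the formal Frobenius theorem, there are coordinates $(p,q)$ on this disc in which they are spanned by the $\partial_p$ and the $\partial_q$. Let $(p',q')$ be the same coordinates in $y'$, and put $\tilde F=(Tx)(p,q')$.

The series $Tx$ satisfies the equations of $Y$, as well as $Q(Tx)\partial_pTx=0$ and $P(Tx)\partial_qTx=0$. These identities persist when $q$ is replaced by $q'$. So $\tilde F$ satisfies the equations of $Y$ and the analogues of (a) and (4.2). By uniqueness, $TF=\tilde F$.

This proves (a) and gives a homomorphism $R\to\mathbb C[[u,v]]$. It is injective, as one sees by setting $u=v$. It therefore extends to $S$, because $\mathbb C[[u,v]]$ is normal. Clearing denominators gives $T\Phi_e(f)=(Tf)(p,q')$ for all $f\in S$, and (b) and (c) follow.

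**Step 2: two retractions.** Let $E_i=\{u_i=0\}$ be a component of $E$ in a coordinate polydisc, and let $j\ne i$. By the computation (4.1), the series $V=\partial_{v_j}F|_{v_i=0}$ satisfies the linear equations
$$\partial_{u_k}V=\Gamma(F)(\partial_{u_k}F,V).$$
On $u=v$ it equals $Q\,\partial_{u_j}x|_{E_i}=0$. Induction on the order in $u-v$ gives $V=0$. Thus $F|_{v_i=0}=F(u,0)$. For $f\in S$, the series $\Phi_e(f)|_{v_i=0}$ is then integral over $\mathbb C[[u]]$, so it is also independent of $v$.

Now solve (4.2) over $B'=\mathcal O(E_i)[[u_i]]$ instead of $B$. This is possible because the components of $x$ lie in $u_iB'$. The ring $B'[[w]]$ is normal, being a power series ring over a completely integrally closed domain. One obtains a homomorphism $S\to B'[[w]]$ whose expansion at each $e'\in E_i$ is $\Phi_{e'}$. Substitute $w_i=-u_i$ and $w_j=0$ for $j\ne i$. By the preceding paragraph, the image of $f$ becomes an element of $B'$ whose expansion at $e'$ is $\Phi_{e'}(f)(u,e')$.

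Lemma 2.2 now gives a homomorphism $\rho_1:S\to S$ with $\rho_1f=\Phi_e(f)(u,0)$ for all $e$. By (b) and (c), it is a retraction onto $S_1$. So $S_1$ is a complete Noetherian local ring, and it is normal as a retract of a normal domain. Symmetrically, $\rho_2f=\Phi_e(f)(0,u)$ defines a retraction onto $S_2$.

**Step 3: the product.** Put $S'=S_1\hat\otimes S_2$. By (c), the composite $S'\to S\to\mathbb C[[u,v]]$ is the completed tensor product of the two inclusions $S_i\subseteq B$. It is therefore injective, so $S'\subseteq S$.

After a substitution $t\mapsto t^k$, any arc of $S$ lifts to an arc $\gamma$ of $W$ through some $e\in E$. Then $F(\gamma(s),\gamma(t))$ is a rectangle with diagonal $x(\gamma)$ and sides $(\rho_1x)(\gamma)$ and $(\rho_2x)(\gamma)$. Lemma 4.1 gives:

$(*)$ *Two arcs of $S$ that agree on $S'$ agree on $R$.*

In particular, an arc that is constant on $S'$ is constant. So $\mathfrak m_{S'}S$ is primary to the maximal ideal, and $S$ is finite over $S'$.

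Suppose that some $x_j$ is not in the fraction field of $S'$. Since the characteristic is zero, $x_j\otimes1-1\otimes x_j$ is not nilpotent in the complete local ring $S\otimes_{S'}S$. It is then nonzero on some arc, contrary to $(*)$. Hence $S'$ and $S$ have the same fraction field. As $S'$ is normal by (F6), $S'=S$. This proves 1.

For 2, lift the arc $(a,b)$ as above. By (c), its rectangle is $x(a(s^k),b(t^k))$. Being a rectangle is not affected by this substitution.

**Step 4: convergence of the factors.** Consider the irreducible analytic subgerms $V\subseteq Y^\nu$ whose ideal in $S$ is generated by a prime $\mathfrak q$ of $S_2$. The germ $Y^\nu$ is one of them. Choose a minimal one.

Suppose that $S_2/\mathfrak q$ is not regular, and let $\mathfrak q'$ define a component of its singular locus. By the Jacobian criterion and (F6), $\mathfrak q'S$ defines a component of the singular locus of $\hat{\mathcal O}_V=S_1\hat\otimes(S_2/\mathfrak q)$. Such components are completions of components of $\operatorname{Sing}V$. This contradicts minimality.

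Hence $\hat{\mathcal O}_V=S_1[[t_1,\dots,t_d]]$. Choose $t_j'\in\mathcal O_V$ with $t_j'\equiv t_j$ modulo $\mathfrak m^2$. Then $\hat{\mathcal O}_V=S_1[[t']]$, so $S_1$ is the completion of the analytic algebra $\mathcal O_V/(t')$. The same argument applies to $S_2$. ∎

## 5. From formal to holomorphic functions

The next theorem corrects a map that is holomorphic to infinite order along its zero set. The maps $\sigma_1,\sigma_2$ are needed only for gluing branches in Subsection 6.5, and $W_1$ may be empty.

**Theorem 5.1.** *Let $\sigma_1,\sigma_2:W_1\to W_0$ be holomorphic maps of complex manifolds, and let $g:W_0\to\mathbb C^m$ be smooth. Assume:*

- *$g$ has a compact zero set $E_0$, and $g\sigma_1$ and $g\sigma_2$ have the same compact zero set $E_1$;*
- *near these sets, $|g|$ and $|g\sigma_1|$ are bounded below by a positive multiple of a power of the distance to them;*
- *$\bar\partial g$ vanishes to infinite order along $E_0$, and $g\sigma_1-g\sigma_2$ along $E_1$.*

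*Then for every $r\ge2$ there is a holomorphic map $G$ from a neighbourhood of $E_0$ to $\mathbb C^m$ such that $G-g=O(|g|^r)$ and $G\sigma_1=G\sigma_2$ near $E_1$.*

*Proof.* The idea is to deform the Koszul complex of $g-c$ holomorphically in the parameter $c\in\mathbb C^m$, and to read off the graph of $G$ as its support.

**Step 1: a differential graded algebra.** Choose smoothly bounded relatively compact neighbourhoods $\Omega_i$ of $E_i$ with $\sigma_j(\bar\Omega_1)\subset\Omega_0$. Let $\mathcal A$ consist of the sums $a+b\epsilon$, where $a$ and $b$ are smooth $(0,*)$-forms on $\bar\Omega_0$ and $\bar\Omega_1$. Here $\epsilon$ has degree one and
$$\epsilon^2=0,\qquad a\epsilon=(\sigma_1^*a)\epsilon,\qquad \epsilon a=(-1)^{|a|}(\sigma_2^*a)\epsilon .$$
The differential is $D=\bar\partial+[\epsilon,\cdot\,]$, with $\bar\partial\epsilon=0$. All brackets are graded commutators.

Let $\Lambda=\bigoplus\Lambda^j$ be the exterior algebra of $(\mathbb C^m)^*$, with $\Lambda^j$ in degree $-j$. Put $L=\mathcal A\otimes\operatorname{End}\Lambda$, with the total grading. The degree in $\mathcal A$ is called the *form degree*. The *curvature* of $\alpha\in L^1$ is $\mathcal K=D\alpha+\alpha^2$. It satisfies $D\mathcal K+[\alpha,\mathcal K]=0$. Call an element *negligible* if it vanishes to infinite order along $E=E_0\sqcup E_1$.

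**Step 2: a formal family.** Let $\kappa\in L^1[[c]]$ be contraction with $g-c$. Its curvature $D\kappa$ is negligible by hypothesis. Off $E$, let $\theta$ be exterior multiplication by $\bar g/|g|^2$. Then $[\kappa,\theta]$ is the scalar $1-\sum c_j\bar g_j/|g|^2$. Dividing $\theta$ by it, as a formal series in $c$, gives $\theta_c$ with $[\kappa,\theta_c]=1$. By the lower bounds, left multiplication by $\theta_c$ preserves negligible elements.

Suppose that $\alpha-\kappa$ is negligible and of positive form degree. Let $\mathcal K_q$, $q\ge1$, be the part of lowest form degree of its curvature. Then $[\kappa,\mathcal K_q]=0$, so $[\kappa,\theta_c\mathcal K_q]=\mathcal K_q$. The curvature of $\alpha-\theta_c\mathcal K_q$ therefore starts in form degree greater than $q$. After finitely many steps one obtains $\alpha(c)\in L^1[[c]]$ with zero curvature, such that $\alpha(c)-\kappa$ is negligible and of positive form degree. Put $d=D+[\alpha(0),\cdot\,]$. Then $d^2=0$.

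**Step 3: a bounded homotopy.** Let $L_\ell$ be the completion of $L$ in the Hölder norm $C^{\ell,1/2}$. Off $E$ one has $d\theta=1+\eta_0$, with $\eta_0$ closed and of positive form degree. Let $\chi$ be a cut-off function that equals $1$ near $E_0$ and has small support. Then $\theta'=(1-\chi)\theta(1+\eta_0)^{-1}$ lies in $L^{-1}$, and $d\theta'=1-\psi$. Here $\psi$ is closed and supported in the interiors of the $\Omega_i$.

With respect to the two components of $\mathcal A$, the operator $d$ is triangular. Its diagonal entries are $\bar\partial$ plus terms of order zero. Its off-diagonal entry is bounded in each Hölder norm. Let $k$ act on each component by a pseudodifferential parametrix of order $-1$ for the Dolbeault complex. Put $h_0(\xi)=\theta'\xi+k(\psi\xi)$. Then
$$dh_0+h_0d=1-T,$$
where $T$ is triangular and bounded on each $L_\ell$, and its diagonal entries gain one derivative. Hence $T^2$ gains one derivative and is compact.

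By Riesz theory, the generalized eigenspace $H$ of $T$ for the eigenvalue $1$ has finite dimension, and $1-T$ is invertible on the kernel of the spectral projection $\Pi$ onto $H$. The elements of $H$ are smooth. So these operators are compatible for different $\ell$, and they commute with $d$ because $T$ does. The operator $h=h_0(1-T)^{-1}(1-\Pi)$ is bounded on each $L_\ell$ and satisfies
$$dh+hd=1-\Pi,\qquad h\Pi=0.$$

**Step 4: a convergent family.** For small $y\in H^1$, let $\beta(y)\in L_2$ be the small solution of $\beta=y-h(\beta^2)$. It depends holomorphically on $y$. The curvature $e=d\beta+\beta^2$ of $\alpha(0)+\beta$ satisfies $d(\beta^2)=[e,\beta]$. Therefore
$$e=\omega(y)+h[e,\beta],\qquad\text{where }\ \omega(y)=dy+\Pi(\beta(y)^2)\in H^2 .$$
Since $\beta$ is small, $e=0$ if and only if $\omega(y)=0$. The same holds for formal series $y(c)$ without constant term.

The family of Step 2 can be brought into this form by a formal gauge transformation
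$$\alpha\mapsto\gamma\alpha\gamma^{-1}-(D\gamma)\gamma^{-1},\qquad\gamma\in1+(c)L^0[[c]].$$
Indeed, put $\beta_c=\alpha(c)-\alpha(0)$ and $\zeta=\beta_c+h(\beta_c^2)$. Then $d\zeta=-\Pi(\beta_c^2)$, so $hd\zeta=0$ and $(1-\Pi)\zeta=dh\zeta$. Thus the term $\eta$ of lowest order in $c$ of $(1-\Pi)\zeta$ satisfies $\eta=dh\eta$. The transformation by $1+h\eta$ removes it. In the limit, $\zeta=y(c)\in H^1[[c]]$, so that $\beta_c=\beta(y(c))$ and $\omega(y(c))=0$.

By (F2), there is a convergent $y'(c)\equiv y(c)$ modulo $(c)^r$ with $\omega(y'(c))=0$. Then $\alpha'(c)=\alpha(0)+\beta(y'(c))$ is a holomorphic family in $L_2$ with zero curvature.

**Step 5: the map $G$.** Let $s(x,c)\in\operatorname{Hom}(\Lambda^1,\Lambda^0)=\mathbb C^m$ be the corresponding component of $\alpha'(c)$. It has form degree zero. Gauge transformations act on the part of form degree zero by conjugation. Hence
$$s(x,c)=A(x,c)\,(g(x)-c)+O(|c|^r)$$
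for a matrix $A$ with $A(x,0)=1$. In particular, $s(x,0)=g(x)$, and $\partial_cs=-1$ on $E_0\times\{0\}$. By the implicit function theorem, the zero set of $s$ near $E_0\times\{0\}$ is the graph of a $C^1$ map $G$ with $G=O(|g|)$. It follows that $G-g=O(|g|^r)$.

In form degree one, the vanishing of the curvature gives $Ds=\lambda s+s\lambda'$. Here $\lambda$ and $\lambda'$ are, up to sign, components of $\alpha'(c)$, and they vanish on $E\times\{0\}$.

On $\Omega_0$, this equation says that $\bar\partial s=0$ wherever $s=0$. Differentiating $s(x,G(x))=0$ gives $\bar\partial G=0$.

The coefficient of $\epsilon$ reads $(1-b)\,\sigma_2^*s=(\sigma_1^*s)(1+b')$, where $b$ and $b'$ vanish on $E_1\times\{0\}$. So $\sigma_1^*s$ and $\sigma_2^*s$ have the same zeros nearby, and $G\sigma_1=G\sigma_2$. ∎

## 6. Newlander–Nirenberg theorem with singularities

### 6.1 Strategy outline

The Taylor series of $J$ at one point splits the complexification of each branch of $X$. By Section 4, the normalized branch is then real analytically isomorphic to a complex germ $Z$. The complex structure of $Z$ is only auxiliary, but $J$ differs from it by a Beltrami form built from holomorphic vector fields. These lift to a resolution, where the classical theorem applies.

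Section 5 produces holomorphic functions on the resolution, and (F3) shows that they descend to smooth charts on $Z$. A second application of Section 5 glues the normalized branches together.

### 6.2 A real analytic model of the normalization

Let $J$ be a smooth endomorphism field near $0\in\mathbb R^N$. Let $X'\subseteq(\mathbb R^N,0)$ be an irreducible real analytic germ of positive dimension, with complexification $Y$. Call $X'$ *admissible* if there is an analytic function $\delta$, vanishing on $\operatorname{Sing}Y$ but not on $Y$, such that $J$ induces an integrable almost complex structure on the manifold $X'\setminus\{\delta=0\}$.

If $J$ is integrable on $X$, then every irreducible component of positive dimension of a germ of $X$ is admissible. One takes $\delta$ to vanish on the other components as well.

Let $X'$ be admissible, and put $P=(1-iJ)/2$ and $Q=1-P$. For analytic vector fields $\xi,\eta$ tangent to $Y$, the following hold on $X'\setminus\{\delta=0\}$:
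$$P\xi\text{ is tangent to }Y,\qquad P^2\xi=P\xi,\qquad Q[P\xi,P\eta]=P[Q\xi,Q\eta]=0.$$
Multiply these identities by $\delta$, apply (F1), and cancel $\delta$ in the domain $R$. It follows that the Taylor series of $P$ and $Q$ satisfy the assumptions of Section 4. The ring $S_1$ consists of the formal $J$-holomorphic functions, and complex conjugation exchanges $S_1$ and $S_2$.

**Proposition 6.1.** *There are a normal complex germ $(Z,0)\subseteq\mathbb C^m$ and a real analytic map $\nu:Z\to X'$ with the following properties.*

1. *The complexification $Z\times\bar Z\to Y$ of $\nu$ is the normalization of $Y$.*
2. *The subrings $S_1$ and $\hat{\mathcal O}_{Z,0}$ of $S$ have the same image in $S/\mathfrak m^2$.*
3. *The image of every neighbourhood of $0$ in $Z$ is a neighbourhood of $0$ in $X'$.*

*Proof.* By Theorem 4.2, $S_1\cong\hat{\mathcal O}_{Z,0}$ for a normal germ $Z$. This gives a formal isomorphism between $Y^\nu$ and $Z\times\bar Z$ that commutes with conjugation. Approximate it modulo $\mathfrak m^2$ by (F2) over $\mathbb R$. This proves 1 and 2.

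For 3, by curve selection it suffices to lift each real analytic arc $\gamma$ of $X'$ through $0$, after a substitution $t\mapsto t^k$. After such a substitution, $\gamma$ lifts to an arc $(a,b)$ of $S_1\hat\otimes S_2$. As $\gamma$ is real, the conjugate arc $(\bar b,\bar a)$ is also a lift. The rectangles $x(a(s),b(t))$ and $x(\bar b(s),\bar a(t))$ have the same diagonal, so they coincide. In particular $x(0,b(t))=x(0,\bar a(t))$.

Now $x(a(s),\bar a(t))$ and $x(a(s),b(t))$ have the same sides, so they coincide too. Hence $(a,\bar a)$ is a real formal lift of $\gamma$. It converges because normalization is finite. ∎

Choose the embedding $Z\subseteq\mathbb C^m$ minimal, and put $Z^\circ=\{\delta\circ\nu\ne0\}$. The map $\nu$ identifies this dense open set with $X'\setminus\{\delta=0\}$, so $J$ is defined on $Z^\circ$.

For $z\in Z$ near $0$, the germ of $Z\times\bar Z$ at $(z,\bar z)$ is the normalization of a branch of $Y$. The real part of that branch is admissible, with the same $\delta$. So *every point of $Z$ can serve as the origin*, after a real analytic change of the model.

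### 6.3 Lifting to a resolution

Until the end of Subsection 6.4, types of forms and $\bar\partial$ refer to the auxiliary complex structure. Let $\pi:W\to Z$ be the functorial resolution, and put $E=\pi^{-1}(0)$.

**Proposition 6.2.** *After shrinking $Z$, the structure $J$ extends from $\pi^{-1}(Z^\circ)$ to a smooth integrable almost complex structure on $W$. Its Cauchy–Riemann equation is*
$$\bar\partial G=\sum_j\tilde\xi_j(G)\,\pi^*\beta_j,\tag{6.1}$$
*where the $\tilde\xi_j$ are holomorphic vector fields on $W$ and the $\beta_j$ are smooth $(0,1)$-forms on $\mathbb C^m$. For $f\in S_1$, the series $\pi^*f$ solves (6.1) formally at every point of $E$.*

*Proof.* Let $\mathcal C$ and $\mathcal E$ be the sheaves of complex-valued real analytic and smooth functions on $Z$. By (F1), $\mathcal E$ is flat over $\mathcal C$. Let $\Omega$ be the sheaf of Kähler differentials of $Z$ modulo torsion. Put
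$$\Omega^{1,0}=\mathcal C\otimes_{\mathcal O}\Omega,\qquad \Omega^{0,1}=\overline{\Omega^{1,0}},\qquad \mathcal N=\Omega^{1,0}\oplus\Omega^{0,1}.$$
Tensoring with $\mathcal E$ gives $\mathcal E^1=\mathcal E^{1,0}\oplus\mathcal E^{0,1}$. Since $\mathcal N$ embeds locally in a free module, sections of $\mathcal E^1$ are determined by their restrictions to $Z^\circ$.

The projection $P^*$ onto the $(1,0)$-forms of $J$ preserves $\mathcal E^1$. To see this, let $\eta$ be a section of $\mathcal N$, and write $\delta$ for $\delta\circ\nu$. For some $k$, the form $\delta^k\eta$ is a $\mathcal C$-linear combination of the $d\nu_i$. As $J$ is smooth on $\mathbb R^N$, it follows that $\delta^kP^*\eta$ lies in $\mathcal E^1$.

By Theorem 4.2 at a point $z$, the module $\hat{\mathcal N}_z$ is generated by $dS_1$ and $dS_2$. On these, $P^*$ acts by $1$ and $0$. So the Taylor series of $\delta^kP^*\eta$ lies in $\delta^k\hat{\mathcal N}_z$, for every $z$. Applying (F1) to $\mathcal N/\delta^k\mathcal N$ gives $P^*\eta\in\mathcal E^1$.

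By Proposition 6.1(2), $P^*$ is congruent modulo $\mathfrak m$ at the origin to the projection onto $\mathcal E^{1,0}$. By Nakayama's lemma, its image near $0$ is the graph of an $\mathcal E$-linear map
$$\mu:\mathcal E^{1,0}\to\mathcal E^{0,1},$$
whose stalk at $0$ has values in $\mathfrak m\,\mathcal E^{0,1}$.

The sheaf $\Omega^{0,1}$ is pulled back from the second factor of $Z\times\bar Z$, so it is flat over $\mathcal O_Z$. Hence so is $\mathcal E^{0,1}$, and
$$\operatorname{Hom}_{\mathcal O}(\Omega,\mathcal E^{0,1})=\operatorname{Hom}_{\mathcal O}(\Omega,\mathcal O)\otimes_{\mathcal O}\mathcal E^{0,1}.$$
Therefore $\mu(\eta)=\sum\eta(\xi_j)\beta_j$, with holomorphic vector fields $\xi_j$ on $Z$. Lift them to $\tilde\xi_j$ by (F4), and put $\tilde\mu(\eta)=\sum\eta(\tilde\xi_j)\pi^*\beta_j$ on $W$.

At a point of $E$, the image of $\tilde\mu$ is spanned by the $\pi^*\beta_j$, and $\bar{\tilde\mu}(\pi^*\beta_j)=\pi^*(\bar\mu\beta_j)$ vanishes there. So $\bar{\tilde\mu}\tilde\mu=0$ on $E$. Near $E$, the graph of $\tilde\mu$ is thus complementary to its conjugate and defines an almost complex structure. It equals $J$ on a dense set, so it is integrable. The last assertion follows from $P^*df=df$ for $f\in S_1$. ∎

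By [NN], this structure makes $W$ a complex manifold, denoted by $W_J$.

### 6.4 The normal case

**Lemma 6.3.** *Let $f$ be continuous on an open subset of $Z$ and $J$-holomorphic on its intersection with $Z^\circ$. Then $f$ is smooth. If it is defined at $0$, then its Taylor series there lies in $S_1$.*

*Proof.* First let $f$ be defined near $0$. By (F5), $G=f\circ\pi$ is holomorphic on $W_J$, so it is smooth and solves (6.1).

Choose a further modification $\tau:W'\to W$, with $W'$ smooth, such that the central fiber of $\pi'=\pi\tau$ is a normal crossing divisor. Put $G'=G\tau$. By (6.1), $\bar\partial G'$ is a smooth combination of the forms $d\bar\pi'_k$.

Let $E_i=\{u_i=0\}$ be a local component of the central fiber, and let $j\neq i$. Then $\partial_{u_j}\pi'_k$ is divisible by $u_i$, so $\partial_{\bar u_j}G'$ is divisible by $\bar u_i$. Hence all the functions $\partial_{u_i}^lG'|_{E_i}$ are holomorphic. By Lemma 2.2, the holomorphic parts of $G'$ along the central fiber come from a single $f_0\in\hat{\mathcal O}_{Z,0}$. Since pull-back of formal functions by $\tau$ is injective, the holomorphic part of $G$ at every point of $E$ is $\pi^*f_0$.

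By Proposition 6.1(2), taking holomorphic parts maps $S_1$ onto $\hat{\mathcal O}_{Z,0}$. Choose $\hat f\in S_1$ with holomorphic part $f_0$. At each point of $E$, the series $G-\pi^*\hat f$ solves (6.1) and has holomorphic part zero. Induction on the degree in $\bar u$ shows that it is zero.

Represent $\hat f$ by a smooth function. The Łojasiewicz inequality for $\pi$ gives $f-\hat f=O(|z|^k)$ on $Z$ for all $k$. Every point can serve as the origin, so $f$ has such an asymptotic expansion at every point of its domain. Thus $f\circ\pi$ satisfies the hypothesis of (F3), and $f$ is smooth. ∎

**Theorem 6.4.** *There is a diffeomorphism $f$ of $(\mathbb C^m,0)$ that maps $Z$ onto a normal complex analytic germ $Z'$. It identifies the continuous functions that are $J$-holomorphic on $Z^\circ$ with the holomorphic functions on $Z'$, and $S_1$ with $\hat{\mathcal O}_{Z',0}$. If $J$ is real analytic, then $f$ can be chosen real analytic.*

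*Proof.* Choose $\hat g_k\in S_1$ with $\hat g_k\equiv z_k$ modulo $\mathfrak m^2$. By Borel's theorem, represent them by a smooth map $g:\mathbb C^m\to\mathbb C^m$. Then $|g|$ is comparable to $|z|$. By Proposition 6.2 and the Łojasiewicz inequality, $g\circ\pi$ satisfies the hypotheses of Theorem 5.1 on $W_J$, with $W_1=\emptyset$. So for any $r$ there is a $J$-holomorphic map $G$ near $E$ with $G-g\circ\pi=O(|\pi|^r)$.

The forms $\pi^*\beta_j$ vanish along the fibers of $\pi$. By (6.1), $G$ is holomorphic for the auxiliary structure on the regular part of each fiber. The fibers are compact and connected, so $G$ is constant on them. Thus $G=f\circ\pi$ with $f$ continuous. By Lemma 6.3, $f$ is smooth and the Taylor series $\hat f_k$ lie in $S_1$.

At a point of $E$, pull-back $S\to\mathbb C[[u,\bar u]]$ is injective. By Chevalley's lemma, if $r$ is large, then an element whose pull-back has order at least $r$ lies in $\mathfrak m^2$. For such $r$ one has $\hat f_k\equiv z_k$ modulo $\mathfrak m^2$. As the embedding of $Z$ is minimal, any smooth extension of $f$ is a diffeomorphism of $(\mathbb C^m,0)$.

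The set $Z'=f(Z)=G(W)$ is complex analytic by Remmert's theorem. It is irreducible at $0$, since $E$ is connected, and it has the same dimension as $Z$. The $\hat f_k$ generate the maximal ideal of $S_1$. So $\hat{\mathcal O}_{Z',0}\to S_1$ is a surjection between domains of equal dimension, hence an isomorphism. Therefore $Z'$ is normal near $0$. The description of its holomorphic functions follows from (F5) and normality.

If $J$ is analytic, then so are $P^*$, $\mu$ and the structure of $W_J$, and hence $G$ is real analytic [EF]. A formal function on an irreducible germ converges if its pull-back under a map of full generic rank converges [Ga]. So the $\hat f_k$ converge, and $f$ can be taken to be their sum. ∎

### 6.5 The general case

**Theorem 6.5.** *Let $J$ be an integrable almost complex structure on a real analytic set $X\subseteq M$. Then $(X,\mathcal O_{X,J})$ is a maximal complex space, and its normalization map is smooth. At a normal point of $X$ there is a holomorphic chart that is a diffeomorphism onto a normal complex germ. It can be chosen real analytic if $J$ is.*

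*Proof.* Work near a non-isolated point $0\in X\subseteq\mathbb R^N$. If $X$ is normal at $0$, then $\nu$ is a real analytic isomorphism of germs. So the last two statements follow from Theorem 6.4.

In general, let $Z$ be the disjoint union of the models of the irreducible components. From now on, give $Z$ the complex structure of Theorem 6.4. After shrinking, $\nu:Z\to X$ is smooth, finite and proper, and it is surjective by Proposition 6.1(3). Put
$$\mathcal R=\{(z_1,z_2)\in Z\times Z:\nu(z_1)=\nu(z_2)\}.$$
By (F5), $\mathcal O_{X,J}$ is the sheaf of holomorphic functions on $Z$ that are invariant under $\mathcal R$.

**Claim.** *$\mathcal R$ is a complex analytic subset of $Z\times Z$.*

In the coordinates of Proposition 6.1, the set $\mathcal R$ is real analytic. The charts of Theorem 6.4 define a smooth integrable structure $J'$ on its ambient space. Let $(z_1,z_2)$ be a manifold point of $\mathcal R$, and let $\gamma=(\gamma_1,\gamma_2)$ be a real analytic arc in $\mathcal R$ through it.

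In holomorphic coordinates, the Taylor series of $\gamma_j$ is an arc $a_j$ of $\hat{\mathcal O}_{Z,z_j}$. Centre $\mathbb R^N$ at $\nu(z_1)=\nu(z_2)$. By Theorem 4.2(2), the two series $\hat\nu(a_j(s),\bar a_j(t))$ are rectangles for the Taylor series of $J$ at that point. They have the same diagonal, so they are equal.

Substitute $(s,t)=(i\lambda,-i\lambda)$. This shows that the real formal arc $\lambda\mapsto(a_1(i\lambda),a_2(i\lambda))$ satisfies the analytic equations of $\mathcal R$. By (F2), its initial velocity $J'\gamma'(0)$ is tangent to $\mathcal R$. (Compare the use of arcs in [Ca].)

Thus $J'$ is an integrable almost complex structure on $\mathcal R$. By Proposition 6.1(3) and Theorem 6.4, every germ of $\mathcal R$ is a finite union of images of complex germs under finite holomorphic maps. This proves the Claim.

It remains to find a finite invariant holomorphic map. At each point of $\nu^{-1}(0)$, let $\hat g$ be the holomorphic part of the Taylor series of $\nu$. The components of $\hat\nu$ generate an $\mathfrak m$-primary ideal of $S$. So those of $\hat g$ generate an $\mathfrak m$-primary ideal of the quotient $S_1$. Represent $\hat g$ by a smooth map $g:Z\to\mathbb C^N$. After shrinking, $|g|$ is bounded below by a positive multiple of a power of the distance to $\nu^{-1}(0)$.

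Let $\pi_0:W_0\to Z$ be a resolution. Let $W_1$ be a resolution of the reduced preimage of $\mathcal R$ in $W_0\times W_0$, with projections $\sigma_1,\sigma_2$. Over $0$, the Taylor series of $g\pi_0\sigma_1$ and of $g\pi_0\sigma_2$ are both the holomorphic part of the single map $\nu\pi_0\sigma_1=\nu\pi_0\sigma_2$. So Theorem 5.1 applies to $g\pi_0$.

The resulting map descends to an $\mathcal R$-invariant holomorphic map $G:Z\to\mathbb C^N$ with $G^{-1}(0)=\nu^{-1}(0)$. Write $G=G_X\circ\nu$. After shrinking, $G$ and $G_X$ are finite proper maps to a ball $B$. The sheaf
$$(G_X)_*\mathcal O_{X,J}=\ker\bigl(\mathrm{pr}_1^*-\mathrm{pr}_2^*:\ G_*\mathcal O_Z\to(G\circ\mathrm{pr}_1)_*\mathcal O_{\mathcal R}\bigr)$$
is a coherent $\mathcal O_B$-algebra. Its stalk at $b$ is the product of the local rings of $\mathcal O_{X,J}$ at the points of $G_X^{-1}(b)$. So the natural map from $X$ to its analytic spectrum is a proper continuous bijection that induces isomorphisms on stalks. Hence $(X,\mathcal O_{X,J})$ is a reduced complex space.

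The set $X^\circ$ lies in its regular part, so the space is maximal by the definition of $\mathcal O_{X,J}$. Finally, $\nu$ is finite and biholomorphic over a dense open set, and $Z$ is normal. So $\nu$ is the normalization. ∎

## 7. Smooth $\bar\partial$-operators on vector bundles

**Corollary 7.1.** *Let $Z\subseteq\mathbb C^m$ be a normal complex space. Let $A$ be an $r\times r$ matrix of smooth $(0,1)$-forms on $\mathbb C^m$ such that $\bar\partial A+A\wedge A=0$ on $Z_{\mathrm{reg}}$. Then near every $z_0\in Z$ there is a smooth map $\gamma:Z\to GL_r(\mathbb C)$ with $\bar\partial\gamma=\gamma A$ on $Z_{\mathrm{reg}}$. In particular, the kernel of $\bar\partial+A$ is a locally free $\mathcal O_Z$-module of rank $r$ that generates the smooth sections.*

*Proof.* Give $X=Z\times\mathbb C^r$ the almost complex structure with $(1,0)$-forms $dz$ and $dv+Av$. It is integrable, because
$$d(dv+Av)=(\partial A)v+(\bar\partial A+A\wedge A)v-A\wedge(dv+Av).$$
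The real analytic set $X$ is normal, so Theorem 6.5 gives a smooth holomorphic chart at $(z_0,0)$ with smooth inverse. Choose $r$ of its components, forming a vector $\phi$, such that $\partial_v\phi(z_0,0)$ is invertible.

Holomorphy of $\phi$ means that $\bar\partial_v\phi=0$ and $\bar\partial_z\phi=(\partial_v\phi)Av$. Differentiating in $v$ at $v=0$ shows that $\gamma=\partial_v\phi(\cdot,0)$ solves $\bar\partial\gamma=\gamma A$. By normality, the kernel of $\bar\partial+A$ is $\gamma^{-1}\mathcal O_Z^r$. ∎

For vector bundles on normal spaces, this removes the hypotheses of real analyticity and tameness from the theorem of [Ku]. It does not contain that theorem, which also covers torsion-free sheaves and maximal spaces.

## 8. Conclusion and further questions

For real analytic sets, the vanishing of the Nijenhuis tensor on the regular part is the only obstruction to a complex structure. Singularities can affect the regularity of the holomorphic charts, and they do so only at non-normal points. The following questions are not settled here.

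1. Which non-normal germs have smooth holomorphic charts for every integrable $J$?
2. Without integrability, is a real analytic set with an almost complex structure still locally homeomorphic to a complex analytic set?
3. Can the real analyticity of $X$ be replaced by a geometric condition, such as being the support of an integral cycle?
4. How many derivatives of $J$ are needed for a given singularity?
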